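\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\cC{{\cal C}}
\def\tC{\widetilde{\cal C}}
\def\cD{{\cal D}}
\def\cH{{\cal H}}
\def\cK{{\cal K}}
\def\cR{{\cal R}}
\def\La{\Lambda}
\def\de{\delta}
\def\ep{\varepsilon}
\def\ph{\varphi}
\def\id{{\rm id}}
\def\sd{{\rm sd}}
\def\sh{{\rm sh}}
\def\per{{\rm per}}
\def\Tot{{\rm Tot}}
\def\Diff{{\rm Diff}}
\def\aff{\mathfrak{aff}}
\def\gl{\mathfrak{gl}}
\def\fn{\mathfrak{n}}
\def\fa{\mathfrak{a}}
\def\BG{\overline{B\Gamma}}
\def\BD{\overline{B{\rm Diff}}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\begin{document}
\title{Lie Algebras of Vector Fields and the\\ Haefliger--Thurston Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Gelfand--Fuks cohomology of the formal vector fields in $n$ variables
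vanishes in degrees $1,\dots,2n$. Haefliger and Thurston conjectured a
corresponding property of the classifying space of $C^\infty$ foliations of
codimension $n$ with trivialized normal bundle, namely that it is
$2n$-connected. We prove this for all $n$. A contraction of a Lie algebra
complex is lifted to the diffeomorphism group up to rapidly decreasing
errors. The errors are removed by a decomposition into plane waves and an
infinite repetition. Applications concern flat bundles and the
integrability of plane fields.
\end{abstract}

\section*{Introduction}

I.~M.~Gelfand and D.~B.~Fuks found a $2n$-connected space $X(n)$ having the
cohomology of the Lie algebra of formal vector fields in $n$ variables
\cite{Fuk}. The continuous cohomology of the vector fields on a manifold is
computed by a space of sections of a bundle with fibre $X(n)$. See
A.~Haefliger \cite{Hae2} and R.~Bott and G.~Segal \cite{BotSeg} for
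$C^\infty$ fields, and N.~Kawazumi \cite{Kaw} and F.~Wagemann \cite{Wag} for
holomorphic ones. A main purpose of these calculations, taken up in the last
section of \cite{Wag}, is to produce characteristic classes of foliations.
Behind it lies the question whether the Lie algebra gives a true picture of
foliations.

In the $C^\infty$ case this question has a precise form. Let $B\Gamma_n$ be
Haefliger's classifying space for codimension $n$, and let $\BG_n$ be the
homotopy fibre of the map $B\Gamma_n\to BGL_n(\R)$ which classifies the normal
bundle. By the Mather--Thurston theorem, $\BG_n$ is to discrete
diffeomorphism groups what $X(n)$ is to Lie algebras of vector fields.
Haefliger suggested \cite{Hae3}, and W.~Thurston conjectured \cite{Thu1},
that it is as highly connected as $X(n)$. This is our result.

\begin{theo}\label{main}
For every $n\geq1$, the space $\BG_n$ is $2n$-connected.
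\end{theo}

The bound is sharp, because the Godbillon--Vey class is non-zero in degree
$2n+1$. Haefliger proved that $\BG_n$ is $n$-connected \cite{Hae1}. Thurston
proved that it is $(n+1)$-connected \cite{Thu1}, which settles the case
$n=1$; see also J.~Mather \cite{Mat2}. This is the best $C^\infty$ bound that
I know in the literature. T.~Tsuboi obtained higher connectivity in low
differentiability, and contractibility in class $C^1$ \cite{Tsu1},
\cite{Tsu2}. S.~Nariman \cite{Nar} describes the state of the problem and
verifies some of its consequences in low degrees.

The idea of the proof is as follows. The vanishing of the Lie algebra
homology can be expressed by differential operators. Used in a Newton
iteration, these show that a cycle of diffeomorphisms bounds up to errors
which decrease faster than any power of the number of simplices. One would
like to put the successive errors into disjoint balls and add them up. But
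an error is a difference of two nearby simplices, and neither of the two is
small enough to be put into such a ball. We therefore decompose the large
part of the error into plane waves. A cell of degree less than $n$ involves
fewer than $n$ wave vectors, so it is constant in some direction. We compress
space in that direction. This does no harm to the plane waves, and it makes
the support of the small part thin. Thin errors are then treated by induction
on the degree.

Several tools come from elsewhere. The infinite repetition goes back to
Mather \cite{Mat1} and was developed for smooth chains by Tsuboi
\cite{Tsu1}. Lemma~\ref{perfect} is a form of Mather's rolling up
\cite{Mat2}. The smoothing is that of Nash and Moser \cite{Ham}. Section~4
uses coset posets as in \cite{AbeHol} and the fibre argument of \cite{Qui}.
Lemma~\ref{capelli} rests on Capelli elements \cite{HowUme}, and
Lemma~\ref{nil} is in the spirit of excision for non-unital rings
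\cite{SusWod}.

The {\bf plan} is the following. Section~1 introduces groups of families of
diffeomorphisms and states the theorem which is proved by induction.
Section~2 passes from the Lie algebra to the group. Section~3 studies
diffeomorphisms with thin support, and section~4 gives the decomposition into
plane waves. The homology is calculated in section~5. Section~6 contains the
applications.

\section*{Notations}

We fix $n\geq2$. The norm $\|f\|_r$ is the supremum over $\R^n$ of the norms
of the derivatives of $f$ of order at most $r$. The closed unit ball is $B$,
and $T_v$ is the translation by $v$. For a subspace $U\subset\R^n$ we write
$x=(x_U,x')$ with $x'\in U^\perp$. Diffeomorphisms act on groups of
diffeomorphisms, and on their chains, by conjugation.

A $j$-simplex of a group $H$ is a tuple of vertices $(g_0,\dots,g_j)$ up to a
common right factor. Its edges are the $g_ag_b^{-1}$, and its successive
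edges are the $g_{a-1}g_a^{-1}$. The unnormalized integral chain complex is
$C(H)$, and $\widetilde C(H)$ is the kernel of $C(H)\to C(1)$. A complex is
{\it acyclic below $p$} if its homology vanishes in degrees $<p$. A group is
called so if $\widetilde C(H)$ is. A {\it $p$-equivalence} is a chain map
which induces isomorphisms in degrees $\leq p$.

\section{Preliminaries}

\subsection{Families}

{\bf 1.1.1} An {\it index set} is a set $\La$ with a function
$\de:\La\to(0,1)$, its {\it scale}. A {\it family} over $\La$ is defined for
all $\lambda$ with $\de_\lambda$ below some positive bound. Families which
agree for small $\de_\lambda$ are identified. All estimates are uniform in
$\lambda$. A family of numbers is
\begin{itemize}
\item {\it flat} if it is $O(\de^q)$ for every $q$,
\item {\it moderate} if it is $O(\de^{-q})$ for some $q$,
\item {\it short} if it is $O(\de^{-\ep})$ for every $\ep>0$,
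\item {\it of order $s$} if it is $O(\de^{s-\ep})$ for every $\ep>0$,
\item {\it infinitesimal} if it is bounded and tends to $0$ with $\de$.
\end{itemize}
A family of maps $f$ is flat, of order $s$ or infinitesimal if $\|f\|_r$ is
so for every $r$. For diffeomorphisms $g$ these words refer to $g-\id$. A set
$I$ which maps to $\La$ inherits the scale, and families pull back to $I$.
Subspaces of $\R^n$ may depend on the index.

{\bf 1.1.2} We use two diagonal arguments. First, countably many flat
families remain flat for the scale $\tau=\de^{\omega(\de)}$, if
$\omega(\de)\leq1/\de$ tends to infinity slowly enough. The family $\tau$ is
itself flat for the scale $\de$. We call it a {\it slow} flat scale for the
given families.

Second, from a sequence of families $c_k$ one can form the family
$c_{k(\de)}$. If $k(\de)\to\infty$ slowly enough, a quantity which is short,
or of order $1$, for every $c_k$ keeps this property. A quantity which is of
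order $k$ for $c_k$ becomes flat.

{\bf 1.1.3} Here are the groups of families which we need. We write $H(I)$
when the index set has to be displayed.
\begin{itemize}
\item $\cH$ consists of the diffeomorphisms $x\mapsto Lx+f(x)$ with $L$
linear and with $L-1$ and $f$ infinitesimal.
\item $G\subset\cH$ consists of the families supported in some ball
independent of $\lambda$.
\item $F\subset G$ consists of the flat families.
\item For $U\neq0$, the {\it thin} group $N_U\subset F$ consists of the
families on whose support $|x_U|$ is flat. We put $N=N_{\R^n}$.
\item $\cH_U\subset\cH$ consists of the $\gamma$ for which
$x'\mapsto\gamma(0,x')_U$ is flat on every bounded set.
\end{itemize}
The groups $F$ and $G$ are normal in $\cH$, and $\cH_U$ normalizes $N_U$.
Theorem~\ref{main} will follow from the next statement.

\begin{theo}\label{thin}
For every index set and every $U\neq0$, one has $H_j(N_U;\Z)=0$ for
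$1\leq j\leq n$.
\end{theo}

\subsection{Chains}

{\bf 1.2.1} A chain of the abstract group $H(\La)$ is called {\it ordinary};
it has a bounded number of terms. A {\it moderate chain} is a family of
chains $c_\lambda$ of moderate $\ell^1$-norm whose simplices, taken together,
form a simplex of $H(I)$. Here $I$ is the set of pairs $(\lambda,\sigma)$
with $\sigma$ occurring in $c_\lambda$. Moderate chains form complexes
$\cC(H)\supset\tC(H)$. Short chains are defined in the same way. If the
fibres of $I\to\La$ have moderate cardinality, summation over the fibres is a
chain map $\cC(H(I))\to\cC(H(\La))$.

Direct sums, tensor products and total complexes of such complexes consist of
moderate (resp.\ short) sums. All our statements are made for all index sets.
An element of a direct sum is a family over the set of labels which occur in
it. Hence acyclicity passes to direct sums, and first quadrant spectral
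sequences can be used as usual. The Eilenberg--Zilber maps and homotopies
have a bounded number of terms, and so has the prism joining a conjugation to
the identity. They therefore act on moderate chains.

{\bf 1.2.2} For each $j$ let $Y_j$ be a family of finite sets of
$j$-simplices, stable under the face maps $d_i$. Assume that the tautological
simplex $\iota_j$ over the index set $Y_j$ is a simplex of $H(Y_j)$. No bound
on the cardinalities is assumed.

\begin{lem}\label{termwise}
Let $H$ be acyclic below $p$ for all index sets. Then there are ordinary
chains $h_j$ of $H(Y_j)$, $1\leq j<p$, such that, with $h_0=0$,
\begin{equation}\label{h}
\partial h_j=\iota_j-\sum_i(-1)^id_i^*h_{j-1}.
\end{equation}
The chain $\zeta=\iota_p-\sum(-1)^id_i^*h_{p-1}$ is a cycle, and
$\sum(-1)^id_i^*\zeta=\partial\iota_{p+1}$.
\end{lem}

{\it Proof:} We have $d_i^*\iota_{j-1}=d_i\iota_j$. By induction and the
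simplicial identities, the right hand side of (\ref{h}) is a cycle. It bounds
if $j<p$. The last formula also follows from the simplicial
identities. $\square$

Evaluating $h_j$ at the points of $Y_j$ gives a contraction with a bounded
number of terms on each simplex. So a cycle of degree $0<j<p$ with simplices
in $Y_j$ bounds, and a $p$-cycle $\sum\pm\sigma$ equals
$\sum\pm\zeta(\sigma)$. In particular $\tC(H)$ is acyclic below $p$.

The same induction works in any complex whose generators have boundedly many
faces. If it is acyclic below $p$ for short (resp.\ moderate) chains, we get
a contraction below $p$, of short (resp.\ moderate) norm, on the generators
of any given chain and their faces. This has two consequences. Acyclicity for
short chains implies acyclicity for moderate chains. The tensor product of
complexes which are acyclic below $p$ and below $q$ is acyclic below $p+q$.

{\bf 1.2.3} If $H$ acts on a group $D$, we put
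\[
K(D,H)=\cC(D\rtimes H)/\cC(H).
\]
By Eilenberg--Zilber this is naturally equivalent to $\cC(H;\tC(D))$, the
bar complex of $H$ with coefficients in $\tC(D)$. If a complex $M$ of
$H$-modules is acyclic below $p$, then so is $\cC(H;M)$, and
\begin{equation}\label{coinv}
H_p\,\cC(H;M)=H_p(M)\,/\,(\mbox{moderate sums of elements }\gamma a-a).
\end{equation}

{\bf 1.2.4} If the vertices of a simplex satisfy $\|g_a-\id\|_1\leq1/2$,
their convex combinations are diffeomorphisms. Forming convex combinations
commutes with right multiplication. So such simplices can be subdivided. Let
$\sd_t$ be an iterated barycentric subdivision of mesh at most $t\leq1/2$,
and let $\sh_t$ be the usual homotopy, with
$\partial\,\sh_t+\sh_t\,\partial=1-\sd_t$. In degrees $\leq n+2$ both have at
most $t^{-b_0}$ terms, where $b_0$ depends only on $n$.

{\bf 1.2.5} We shall meet equivalence relations defined by asking that
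certain pseudo-distances be flat (resp.\ of order $k$). A moderate (resp.\
short) sum of equivalence classes is a sum of representatives, modulo
moderate (resp.\ short) sums of differences of equivalent terms.

Given an identity between such sums, join the terms which are matched by
these differences, and call the connected components {\it clusters}. By the
triangle inequality, all terms of a cluster are equivalent, uniformly. If we
replace them by one representative, the identity holds exactly. Two facts
follow.

(a) The complex of tuples of mutually equivalent elements is a resolution of
the group of sums of classes. Indeed, one takes the cone on the
representative in each cluster.

(b) A direct sum indexed by equivalence classes can be treated as in 1.2.1,
with the clusters as labels.

{\bf 1.2.6} Let $\cK\subset\tC(G)$ be the subcomplex of moderate sums of
differences $\sigma-\sigma'$ in which corresponding edges of $\sigma$ and
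$\sigma'$ are congruent modulo $F$. It contains $\tC(N)$. The errors of the
Newton iteration will lie in $\cK$.

\section{The link between the Lie algebra and the group}

\subsection{Vanishing for the Lie algebra}

{\bf 2.1.1} In this subsection tensor products and Lie algebra homology are
taken over $\Q$, without completion. Let $V=\Q^n$, and let $\cD$ be the
algebra of differential operators with polynomial coefficients on $V$-valued
functions of $n$ variables. The Lie algebra $\aff=V\rtimes\gl_n$ of affine
vector fields maps to $\cD$ by the Lie derivative.

\begin{lem}\label{capelli}
For every $\cD$-module $M$ and $1\leq b\leq n$, one has
$H_*(\aff;M^{\otimes b})=0$.
\end{lem}

{\it Proof:} It suffices to show that $H_*(\aff;\cD^{\otimes b})=0$. The
complex computing this homology is a bounded complex of free right
$\cD^{\otimes b}$-modules. If it is acyclic, it is contractible, and we can
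tensor it with $M^{\otimes b}$.

Use the variables $y=x_1$ and $u_a=x_a-x_1$, $2\leq a\leq b$. Let $\cD'$ be
the algebra of differential operators in $u$ with values in
${\rm End}(V^{\otimes b})$. Translations act by the $\partial/\partial y^j$.
So $H_*(V;\cD^{\otimes b})$ is concentrated in degree $0$, where it is
$\Q[y]\otimes\cD'$. On this space $y^i\partial/\partial y^j$ acts by
$-\de_{ij}$. Hence $\gl_n$ acts through $\cD'$, by the operators which define
the representation
\[
\Q[u]\otimes V^{\otimes b}\otimes{\det}^{-1}.
\]
Here the coordinate functions have the weights $\epsilon_i$, and $V$ has the
weights $-\epsilon_i$. Since $b-1<n$, Cauchy's formula shows that the highest
weights in $\Q[u]$ have last coordinate $0$. So the highest weights $\nu$ of
the whole representation satisfy $-b-1\leq\nu_n\leq-1$.

By Harish-Chandra's theorem, $U(\gl_n)$ has a central element which acts in
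highest weight $\nu$ by
\[
\prod_{i=1}^n\ \prod_{c=1}^{b+1}(\nu_i+n-i+c).
\]
It kills the representation above, so its image in $\cD'$ is zero. But on
$\gl_n$-homology a central element acts by its value in the trivial
representation, and this value is not zero. Hence the homology
vanishes. $\square$

{\bf 2.1.2} Let $\xi_1,\dots,\xi_j$ be variable vector fields supported in
$B$. Let $\cR_j$ be the ring of those functions of $(\xi,x)$ which are
polynomials in the derivatives $\partial^\alpha\xi_a(x)$, with smooth
coefficients compactly supported in the interior of $2B$. Then $\cR_j^n$ is a
Lie algebra of vector fields and a $\cD$-module, and it contains the $\xi_a$.
Fix an integer $k\geq1$ and put
\[
\fn=\bigoplus_{s\in\Q,\ 0<s\leq k}t^s\,\cR_j^n ,
\]
where powers of $t$ above $k$ are set to zero.

\begin{lem}\label{nil}
$H_i(\fn)=0$ for $1\leq i\leq n$.
\end{lem}

{\it Proof:} Let $i\leq n$ be the least positive degree with
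$H=H_i(\fn)\neq0$. As $\Lambda^b\fn$ is a direct summand of
$\fn^{\otimes b}$, Lemma~\ref{capelli} shows that
$H_i(\aff;\Lambda^{>0}\fn)=0$. This means $H=\aff\cdot H$. We shall prove
that $X^i=0$ on $H$ for every $X\in\aff$. Then the image of $U(\aff)$ in
${\rm End}(H)$ is finite dimensional by Poincar\'e--Birkhoff--Witt. Its
augmentation ideal is nilpotent by Engel's theorem, so $H=0$, a
contradiction.

Let $\fa$ be the abelian Lie algebra spanned by the $t^sX$, $s>0$. On any
finite subset of $\fn$, the derivation $t^sX$ agrees with the inner
derivation $t^s\chi X$, for a cut-off function $\chi$. So $\fa$ acts
trivially on $H$, and $H=H_i(\fa;\Lambda^{>0}\fn)$. Filtering by the exterior
degree, we see that it suffices to show that $X$ acts by zero on
$H_*(\fa;\fn^{\otimes b})$.

Write $t_a$ and $X_a$ for the operators on the $a$-th factor. Put
$X(s)=\sum_at_a^sX_a$ and $\pi=t_1\cdots t_b$. With the elementary symmetric
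functions $e_m$ we have
\[
\sum_{m=0}^b(-1)^m\,e_{b-m}(t_1^s,\dots,t_b^s)\,X(ms)=0 .
\]
For $m\geq1$ the operator $X(ms)$ comes from $\fa$, so it is zero on
homology. Therefore $\pi^sX(0)$ is zero on homology for every $s>0$.

Finally, let $\fn_s$ be the module with exponents in $[s,k+s)$. Then $\fn$ is
the direct limit of the $\fn_s$ as $s\to0$. All the $\fn_s$ are isomorphic,
and $\fn_{2s}\to\fn_s$ corresponds to multiplication by $t^s$. So every
homology class is divisible by some $\pi^s$, and $X(0)$ kills it. $\square$

\subsection{A universal formula}

{\bf 2.2.1} The expressions $\id+f$, $f\in\fn$, form a group $Q_j$ when
composed by Taylor's formula. The formal flow identifies it with $\exp\fn$.
For a finite dimensional nilpotent Lie algebra over $\Q$, the integral
homology of its exponential group equals the Lie algebra homology in positive
degrees \cite{Pic}, \cite{HiMiRo}. Our $\fn$ is a union of such algebras. By
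Lemma~\ref{nil}, $Q_j$ is acyclic below $n+1$.

Let $\iota_j$ be the simplex of $Q_j$ with successive edges $\id+t\xi_a$. A
face of $\iota_j$ has successive edges $\id+t\xi'_a$, where the $\xi'_a$ are
power series in $t$ whose coefficients lie in $\cR_j^n$ and vanish outside
$B$. Substituting these series for the variables defines homomorphisms
$d_i^*:Q_{j-1}\to Q_j$. They satisfy the cosimplicial identities and send
$\iota_{j-1}$ to $d_i\iota_j$. The induction of Lemma~\ref{termwise} now
gives chains
\[
h_j\in C_{j+1}(Q_j),\qquad1\leq j\leq n,
\]
which satisfy (\ref{h}). We fix them once for each $k$.

\subsection{The iteration}

{\bf 2.3.1} Give $\La'=\La\times\N$ the scale $\de_\lambda^{2^j}$. Let $S$ be
the pull-back by $(\lambda,j)\mapsto(\lambda,j+1)$. It preserves flat and
moderate families. Let $\rho$ be the conjugation by $x\mapsto3x$.

\begin{prop}\label{newton}
Let $z$ be a cycle of $\widetilde C(N(\La))$ of degree $p$, $1\leq p\leq n$.
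There is a cycle $e$ of $\cK(\La')$ with $e_{\lambda,0}=z_\lambda$ which is
homologous to $\rho Se$ in $\cK(\La')$.
\end{prop}

{\it Proof:} A {\it pair chain} is a chain presented as
$\sum\pm(\sigma-\sigma')$. Its {\it length} is the number of terms. Its
{\it spread} is the largest $C^0$-distance between corresponding edges of
$\sigma$ and $\sigma'$. Consider a family of pair chains with edges in $G$,
moderate length and flat spread. It lies in $\cK$, because
$\|f\|_r^2\leq C\|f\|_0\|f\|_{2r}$.

Let $J_\mu$ be the convolution at scale $1/\mu$ with a Schwartz function
whose Fourier transform is $1$ near $0$, followed by a fixed cut-off which is
$1$ on $2B$ and is supported in $3B$. For $f$ supported in $2B$ and
$\mu\geq1$, $r\geq1$, we have
\[
\|J_\mu f\|_r\leq C_r\|f\|_r,\quad
\|J_\mu f\|_r\leq C_r\mu^{r-1}\|f\|_1,\quad
\|f-J_\mu f\|_0\leq C_r\mu^{-r}\|f\|_r .
\]
Put $A_1=1/2$. For $r\geq2$ choose $A_r\geq C_r$ so that it bounds
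$\|g-\id\|_r$ for all edges $g$ of $z$. Call a simplex {\it $\mu$-tame} if it
has a representative whose vertices satisfy
$\|g-\id\|_r\leq A_r\mu^{r-1}$ for all $r\geq1$. This property passes to
faces and to subdivisions, since it is convex.

{\it One step.} Fix $k$, and let $\ep$ and $t$ be small. Put $\mu=t^{-\ep}$
and $\mu^+=t^{-3\ep/2}$. Let $e$ be a pair cycle of degree $p$ and spread
$\eta$, with $\mu$-tame simplices supported in $B$.

A simplex $\sigma$ of $\sd_te$, or a face of one, has successive edges
$\id+t\xi_a$ with $\|\xi_a\|_r=O(\mu^r)$. Define $h(\sigma)$ as follows.
Write each simplex of $h_j$ with last vertex $\id$. Evaluate the other
vertices $\id+f$ at these $t$ and $\xi_a$, and replace $f$ by $J_{\mu^+}f$.
There are $s>0$ and $d$, depending only on $k$, such that
\begin{equation}\label{size}
\|f\|_r\leq C_{k,r}\,t^s\mu^{r+d}.
\end{equation}
For small $\ep$ and $t$ the simplices of $h(\sigma)$ are therefore
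$\mu^+$-tame. Put
\[
c=\sh_te+h(\sd_te),\qquad
e^+=e-\partial c=(1-\partial h-h\partial)\,\sd_te .
\]

By (\ref{h}), the formal versions of the terms of
$(1-\partial h-h\partial)\sigma$ cancel in pairs. The actual edges differ
from the values of the formal ones by Taylor remainders and by smoothing
errors. The first are $O(t^k\mu^d)$, after enlarging $d$. By (\ref{size}) the
second are $O(\mu^d(\mu/\mu^+)^r)$ for every $r$, hence $O(t^k)$.

The operators $\sh_t$ and $\sd_t$ multiply spreads by a constant. For two
paired simplices of $\sd_te$, the $\xi_a$ differ by $O(\eta/t)$ in $C^0$. By
interpolation they differ by $O((\eta/t)^{1/2}\mu^d)$ in $C^d$.

It follows that there are $\ep(k)>0$ and $t(k,\ep)>0$ such that, for
$\ep\leq\ep(k)$ and $t\leq t(k,\ep)$:
\begin{enumerate}
\item[(i)] $e^+$ is a pair cycle of spread at most $t^{k-1}$, with
$\mu^+$-tame simplices supported in $3B$;
\item[(ii)] $c$ is a pair chain of spread at most $t^{-1}\eta^{1/2}$;
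\item[(iii)] the lengths of $c$ and $e^+$ are at most $t^{-b_0-1}$ times that
of $e$;
\item[(iv)] the edges of $e^+$ and of $h(\sd_te)$ satisfy an estimate of the
form (\ref{size}).
\end{enumerate}
The cycle $\rho^{-1}e^+$ is $3\mu^+$-tame and is supported in $B$.

{\it The choice of parameters.} Put $\ep_i=(4/5)^i$ for large $i$. Let
$k_i\to\infty$ so slowly that $\ep_i\leq\ep(k_i)$ and $\ep_i(i+d)<s$, where
$s$ and $d$ belong to $k_i$. Choose numbers $t_i\leq t(k_i,\ep_i)$ with
$t_{i+1}\leq t_i^2$. Take them so small that, for $t\leq t_i$, the bound in
(iv) is at most $1/i$ for $r\leq i$, and $3t^{-3\ep_i/2}\leq
t^{-2\ep_{i+1}}$. For $t\in(t_{i+1},t_i]$ use the parameters $(k_i,\ep_i)$.
Then the cycle $\rho^{-1}e^+$ obtained with $t$ is an admissible input for
the step with $t^2$.

For small $\de_\lambda$, start from $e_{\lambda,0}=z_\lambda$, each simplex
being paired with the trivial one. Apply the step with
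$t=\de_\lambda^{2^j}$, and put $e_{\lambda,j+1}=\rho^{-1}e_{\lambda,j}^+$. By
(iii), the length of $e_{\lambda,j}$ is $O(t^{-b_0-1})$. By (i) and (ii), the
spreads of $e$ and $c$ are flat on $\La'$. By (iv), the edges of $e$ and of
$h(\sd_te)$ are infinitesimal on $\La'$, and hence so are those of $\sh_te$.
Thus $e$ and $c$ lie in $\cK(\La')$, and $e-\partial c=\rho Se$. $\square$

\section{The thin groups}

From here to the end of 5.2 we fix $p$ with $1\leq p\leq n$, and we assume
that {\it $N_U$ is acyclic below $p$ for all index sets and all $U\neq0$.}
For $p=1$ this is no assumption.

\subsection{Moderate sums}

{\bf 3.1.1} Let $N_U^\tau$ be the thin group for a flat scale $\tau$. By
1.1.2, every finite subset of $N_U$ lies in some $N_U^\tau$. We use two
remarks.

First, let $\alpha,\beta:H\to H'$ be homomorphisms with commuting images. If
$H$ is acyclic below $p$, the K\"unneth formula gives
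\begin{equation}\label{add}
(\alpha\beta)_*=\alpha_*+\beta_*\quad\mbox{on }H_p(H).
\end{equation}

Second, a translation by a flat vector $v\in U$ acts trivially on $H_*(N_U)$.
Indeed, on the supports of finitely many elements of $N_U$ it agrees with the
element $x\mapsto x+\chi(x_U/\ell)\chi(x'/R)v$ of $N_U$. Here $\chi$ is a
cut-off function, $\ell$ is a slow flat scale and $R$ is a large constant.

{\bf 3.1.2} Choose a unit vector $v_0\in U$. Let $I\to\La$ have finite
fibres. Let $u:I\to\Z$ be injective on the fibres, with $\tau u$ flat.
Translate the component $g_i$ of $g\in N_U^\tau(I)$ by $\tau u_iv_0$. Over
each $\lambda$ the translates have disjoint supports. Their product defines a
homomorphism, the {\it placement},
\[
\Theta_u:N_U^\tau(I)\longrightarrow N_U(\La).
\]
Let $a\in H_p(N_U^\tau(I))$. By (\ref{add}), $\Theta_u(a)$ is additive with
respect to arbitrary finite partitions of $I$. By the second remark, it does
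not change if we add to $u$ a family of integers $c_\lambda$ with $\tau c$
flat.

\begin{lem}\label{slide}
(a) Suppose that over each $\lambda$ the progressions
$\{u_i+jc:0\leq j\leq m_i\}$ are pairwise disjoint, and that they are flat
after multiplication by $\tau$. Then $\Theta_u(a)=\Theta_{u+mc}(a)$.

(b) For moderate $u$, the class $\Theta(a)=\Theta_u(a)$ does not depend on
$u$.
\end{lem}

{\it Proof:} (a) Pull $a$ back to the set of all pairs $(i,j)$, placed at
$u_i+jc$. The resulting class is the sum of $\Theta_u(a)$ and the
contribution of the pairs with $j\geq1$. It is also the sum of
$\Theta_{u+mc}(a)$ and the contribution of the pairs with $j<m_i$. These two
contributions differ by a translation, so they are equal.

(b) We may assume that $u$ and $u'$ take values in $[1,l-1]$, with $l$
moderate. Apply (a) to pass from $u$ to $u+lu$ with step $l$, then to $u'+lu$
with step $\pm1$, and then to $u'$ with step $-l$. For the second move, first
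split $I$ according to the sign of $u'-u$. $\square$

{\bf 3.1.3} Placements convert moderate sums into ordinary chains.

\begin{lem}\label{sums}
The map $H_p(N_U)\to H_p\,\cC(N_U)$ is an isomorphism.
\end{lem}

{\it Proof:} Given a moderate chain, let $Y_j$ consist of its simplices and
their faces. Choose a slow flat $\tau$. Apply Lemma~\ref{termwise} to
$N_U^\tau$, obtaining the cycle $\zeta$.

{\it Surjectivity.} A moderate $p$-cycle $\sum\pm\sigma$ equals
$\sum\pm\zeta(\sigma)$. So it is the difference of two cycles, each of which
is the sum over the fibres of an ordinary cycle $a$ of some $N_U^\tau(I)$.
Number each fibre by $1,2,\dots$. Consider three homomorphisms
$N_U^\tau(I)\to N_U(I)$. The first, $\alpha$, translates $g_i$ by
$i\tau v_0$. The other two are
\[
\beta(g)_i=\prod_{i'\leq i}\alpha(g)_{i'},\qquad
\beta^-(g)_i=\prod_{i'<i}\alpha(g)_{i'} .
\]
By 3.1.1, $\beta a-\beta^-a$ is homologous to $a$ in $N_U(I)$. Sum this
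relation over the fibres. The left side telescopes, and the sum of $a$ is
seen to be homologous to the ordinary cycle $\Theta(a)$.

{\it Injectivity.} Let an ordinary cycle $z$ bound a moderate chain $c$, and
include the simplices of $z$ in $Y_p$. For a map $f:I\to Y_p$, where the
fibres of $I$ have moderate cardinality, put $\langle f\rangle=
\Theta(f^*\zeta)\in H_p(N_U)$. By Lemma~\ref{slide}, this class is additive
for disjoint unions and invariant under bijections over $Y_p$.

Let $I_+$ and $I_-$ list the positive and the negative terms of $c$, with
multiplicities. Since $\sum(-1)^id_i^*\zeta$ bounds, we have
$\sum(-1)^i\langle d_i|_{I_\pm}\rangle=0$. As $\partial c=z$, the signed list
of all faces and of the terms of $-z$ cancels in pairs. Hence
$\sum\pm\langle\sigma\rangle=0$, where $\sigma$ runs over the terms of $z$.
This sum is the class of $\sum\pm\zeta(\sigma)=z$. $\square$

\subsection{Conjugations}

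{\bf 3.2.1} The next lemma moves a thin cycle to a place where a given
diffeomorphism can be applied to it alone.

\begin{lem}\label{conj}
The group $\cH_U$ acts trivially on $H_p(N_U)$.
\end{lem}

{\it Proof:} Let $\gamma\in\cH_U$, and let $a$ be a $p$-cycle of $N_U^\tau$.
Choose a flat multiple $\ell$ of $\tau$ which is slow for $\tau$ and for the
map $\gamma(0,x')_U$. Let $N'\subset N_U$ be the subgroup of the elements
which are flat for the scale $\ell$. Put $T=T_{\ell v_0}$.

Apply Lemma~\ref{slide}(a) with $I=\La$, $c=1$ and $m=\ell/\tau$. Its proof
uses only placements and the translation by $\tau v_0$, which we cut off at
the scale $\ell$. All these lie in $N'$. So $a$ is homologous to $Ta$ in
$N'$.

In the coordinates $(x_U/\ell,x')$, the map $T\gamma T^{-1}-\id$ is
infinitesimal on bounded sets. Multiply it by a cut-off function which is
supported in $|x_U-\ell v_0|\leq\ell/2$ and equals $1$ on the support of
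$Ta$, and add $\id$. We get a diffeomorphism $\Phi$, and the derivatives of
$\Phi^{\pm1}$ are bounded by powers of $1/\ell$. So $\Phi$ conjugates $N'$
into $N_U$. Moreover $\Phi a=a$ and $\Phi Ta=T\gamma a$. Hence $a$ is
homologous to $T\gamma a$ in $N_U$, and so to $\gamma a$. $\square$

\begin{cor}\label{micro}
The inclusion $N\subset N_U$ induces an isomorphism on $H_p$. The conjugation
$\rho$ acts trivially on $H_p(N)$.
\end{cor}

{\it Proof:} Let $\kappa\in\cH_U$, let $l$ be moderate, and suppose that the
cycles $\kappa^ja$, $0\leq j\leq l$, form a family in $N_U$. Apply
Lemma~\ref{conj} over the set of pairs $(\lambda,j)$ and sum over $j$. By
Lemma~\ref{sums}, $\kappa^la$ is homologous to $a$.

This gives the statement about $\rho$, since the dilation by $3$ is a
moderate power of an infinitesimal dilation. Next take
$\kappa(x)=(x_U,(1-\de)x')$, and choose $l$ so that $(1-\de)^l$ is a slow
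flat scale. Then $l$ is moderate, and $\kappa^l$ carries any given ordinary
chain of $N_U$ into $N$. The argument above applies both in $N_U$ and in $N$.
It gives surjectivity and injectivity. $\square$

{\bf 3.2.2} The following lemma is needed only to reach the last degree
$p=n$.

\begin{lem}\label{perfect}
If $p\geq2$, the group $F$ is perfect.
\end{lem}

{\it Proof:} Let $g\in F$ and let $\tau$ be a slow flat scale. Let $\chi$ be
a function of the first coordinate, of period $4\tau$, equal to $0$ on
$[0,\tau]$ and to $1$ on $[2\tau,3\tau]$. Write $g$ as the product of
$\id+\chi\cdot(g-\id)$ and a second factor. Each of the two factors has the
form $\prod_{i=0}^lT^ig_iT^{-i}$. Here $T$ is the translation by $4\tau$ in
the first coordinate, the $g_i$ are supported in one slab of width $3\tau$,
and $l=O(1/\tau)$.

The products $w_i=g_0\cdots g_i$ are flat, and so is
$w=\prod_{i=0}^lT^iw_iT^{-i}$. We have
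\[
(TwT^{-1})^{-1}w=\Big(\prod_{i=0}^lT^ig_iT^{-i}\Big)\,
T^{l+1}w_l^{-1}T^{-l-1}.
\]
The left side is a commutator in $F$, after cutting off $T$. The last factor
lies in a translate of $N_U$, with $U$ the first axis, and this group is
perfect by assumption. $\square$

\section{Plane waves}

{\bf 4.1.1} Fix a period $R>0$. Let $P\subset\cH$ be the group of the
$\id+f$ with $f$ periodic under $R\Z^n$. Let $P^{(k)}$ be its subgroup of
elements of order $k$. For $k\geq1$, the quotient $P^{(k)}/P^{(k+1)}$ is
central in $P^{(1)}/P^{(k+1)}$, and its group law is the addition of the maps
$f$.

Let $W\subset\R^n$ be a rational subspace. The Fourier frequencies of $f$ lie
in $W$ if and only if $f$ is invariant under translations by $W^\perp$. Let
$P_W\subset P^{(1)}$ consist of the elements for which $f(\cdot+u)-f$ is
flat, uniformly in $u\in W^\perp$. Define $P_W^k$ in the same way, with ``of
order $k$'' in place of ``flat''. Averaging over $W^\perp$ shows that $P^k_W$
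is the product of $P^{(k)}$ and the group of invariant elements. Two elements
have the same right coset modulo $P^k_W$ if and only if their conjugates
$g^{-1}T_ug$ agree to order $k$, uniformly in $u\in W^\perp$. So 1.2.5
applies to these cosets.

A {\it flag} $\ph$ is a chain $W_0\subsetneq\dots\subsetneq W_a$ of rational
subspaces different from $\R^n$. We write $\Tot_\ph$ for a total complex
whose $a$-th column is a direct sum over the flags with $a+1$ members. Its
horizontal differential is the alternating sum of the maps which omit a
member.

\begin{prop}\label{waves}
Let $D=F^m$, and suppose that $\tC(D)$ is acyclic below $c$, where $c=1$ or
$2$. Then
\[
\Tot_\ph\,K(D,P_{W_0})\longrightarrow K(D,P)
\]
is an $(n+c-2)$-equivalence.
\end{prop}

{\bf 4.1.2} Put $Q^k_W=P^k_W/P^{(k)}$. For a rational subspace $E$, let
$\Pi_k(E)$ be the poset of pairs $(W,Q^k_Wq)$ with $W\subsetneq E$ and
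$q\in Q^k_E$, ordered by inclusion.

\begin{lem}\label{cosets}
The augmented complex of short chains of $\Pi_k(E)$ is acyclic below
$\dim E-1$.
\end{lem}

{\it Proof:} We may assume $E\neq0$, and we use induction on $k$. For $k=1$
the groups are trivial and the poset has a least element.

Let $f:\Pi_{k+1}(E)\to\Pi_k(E)$ be the projection. For $y=(W,Q_W^kq)$
consider the posets
\[
\Pi^-_y=\{y':y'<y\},\qquad\Pi^+_y=\{x:f(x)\geq y\}.
\]
Right translation by a representative of $q$ identifies $\Pi_y^-$ with
$\Pi_k(W)$. So its augmented complex is acyclic below $\dim W-1$. Let $Z_W$
be the kernel of $Q^{k+1}_W\to Q^k_W$. It is central, and consists of the
classes of vector fields of order $k$ with frequencies in $W$. The same
translation identifies $\Pi_y^+$ with the poset of pairs $(W',\zeta)$, where
$W\subset W'\subsetneq E$ and $\zeta\in Z_E/Z_{W'}$.

Put $d=\dim E-\dim W$. We claim that the augmented complex of $\Pi_y^+$ is
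acyclic below $d-1$. Take a short cycle. For every $\ep>0$, the frequencies
above $\de^{-\ep}$ contribute flat terms. By a diagonal argument we may
assume that only frequencies of short length occur. They lie on a short set
of lines. So we may replace $Z_E/Z_W$ by the direct sum, over those of these
lines $\ell$ which are not in $W$, of the groups $Z_\ell$ of vector fields
with non-zero frequencies on $\ell$. After choosing representatives in the
clusters for each $\ell$, our cycle is a cycle for this direct sum in the
usual sense.

Join each element of $Z_\ell$ to $0$ by an edge, and let $X$ be the product
of the resulting trees. It is a cube complex. Let $X_{W'}$ be the union of
the cubes whose directions $\ell$ all lie in $W'$. Contract the trees one
after the other. This shows that $X$ is contractible and that the natural map
from $X_{W'}$ to the set $Z_E/Z_{W'}$ is a homotopy equivalence. These
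homotopies multiply the number of terms by at most the number of lines, and
they only produce vector fields of order $k$. So it suffices to study the
total complex of the $X_{W'}$.

The directions of a cube of dimension less than $d$ span, together with $W$,
a proper subspace of $E$. Hence the $W'$ for which this cube lies in $X_{W'}$
form a poset with a least element. So the map from the total complex to the
chains of $X$ is an equivalence on the parts generated by the cubes of
dimension less than $d$. The other generators have degree at least $d$. This
proves the claim.

Now form the double complex of pairs of chains $y_0<\dots<y_a$ and
$x_0<\dots<x_b$ with $y_a\leq f(x_0)$. For fixed $x$'s the $y$'s form a cone.
So the double complex computes the homology of $\Pi_{k+1}(E)$. Forgetting the
$x$'s maps it to the complex of $\Pi_k(E)$. Filter the cone of this map by
the dimension of the subspace $W$ belonging to $y=y_a$. The graded pieces are
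direct sums over $y$ of the tensor products of the augmented complexes of
$\Pi_y^-$ and $\Pi^+_y$, shifted by $2$. By 1.2.2 and 1.2.5(b) they are
acyclic below
\[
(\dim W-1)+(d-1)+2=\dim E .
\]
Thus $\Pi_{k+1}(E)$ and $\Pi_k(E)$ have the same homology in degrees
$\leq\dim E-2$. $\square$

{\bf 4.1.3} {\it Proof of Proposition~\ref{waves}:} The operators $\sd_\de$
and $\sh_\de$ commute with right multiplication, so they act on bar complexes
with coefficients. They show that we may replace $P$ by $P^{(1)}$.

For a subgroup $H\subset P^{(1)}$, let ${\cal E}(H)$ be the complex of tuples
of elements of $P^{(1)}$ which lie in one right coset of $H$. It is free over
$P^{(1)}$, and
${\cal E}(H)\otimes_{P^{(1)}}\tC(D)=\cC(H;\tC(D))$. Put
\[
{\cal Y}=\Tot_\ph\,{\cal E}(P_{W_0}),\qquad
{\cal Y}^k=\Tot_\ph\,{\cal E}(P^k_{W_0}).
\]
By 1.2.5(a), the short chains of ${\cal Y}^k$ compute the homology of
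$\Pi_k(\R^n)$. So a reduced short cycle of ${\cal Y}$ of degree $\leq n-2$
bounds a short chain in every ${\cal Y}^k$. By 1.1.2 it bounds a short chain
in ${\cal Y}$. By 1.2.2 the same holds for moderate chains.

The complex ${\cal E}(P^{(1)})$ is contractible. Hence the cone $M$ of
${\cal Y}\to{\cal E}(P^{(1)})$ is acyclic below $n$. As $M$ is free, the cone
of the map in the proposition is equivalent to
$\cC(P^{(1)};M\otimes\tC(D))$. This complex is acyclic below $n+c$. $\square$

\section{Calculating the homology}

\subsection{The complex of errors}

{\bf 5.1.1} Let $D=F^m$. For a flag $\ph$ put $U=W_a^\perp$ and
$U'=W_0^\perp$, so that $0\neq U\subset U'$. Let $\cH_\ph$ be the group of
the $x\mapsto Lx+f(x)$ in $\cH$ such that $L-1$ has image in $U$ and
$f(\cdot+u)-f$ is flat, uniformly in $u\in U'$. It contains $P_{W_0}$, and it
increases when a member of the flag is omitted.

\begin{lem}\label{compress}
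The map $\tC(N^m)\to K(D,\cH_\ph)$ is a $p$-equivalence.
\end{lem}

{\it Proof:} Put $\cH'=\cH_\ph\cap\cH_U$ and $\kappa(x)=((1-\de)x_U,x')$.
Then $\kappa\in\cH'$. Given a moderate chain of $D\rtimes\cH_\ph$, choose a
moderate $l$ such that $\theta=(1-\de)^l$ is a slow flat scale for it.

For an element $Lx+f(x)$ of $\cH_\ph$, the map $f$ is the sum of $f(0,x')$
and a flat term. Conjugation by $\kappa^j$, $0\leq j\leq l$, increases
neither $L-1$ nor the norms of $f(0,x')$. It multiplies the $C^r$-norm of a
flat term by at most $\theta^{-r}$, and such a term stays flat. So the
conjugates of our chain form a family of chains of $D\rtimes\cH_\ph$.

For $j=l$ they lie in $N_U^m\rtimes\cH'$. Indeed, the supports of the
elements of $F$ have been compressed by $\theta$ along $U$, and the
$U$-components of $Lx'$ and of $f$ have been multiplied by $\theta$. The sum
of the $l$ prisms is a moderate homotopy from the identity to $\kappa^l$, and
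it preserves the subcomplex $K(N_U^m,\cH')$. Hence
\[
K(N_U^m,\cH')\longrightarrow K(D,\cH_\ph)
\]
is a quasi-isomorphism.

By 1.2.2 and Lemma~\ref{sums}, $\tC(N_U^m)$ is acyclic below $p$, and its
homology in degree $p$ is $H_p(N_U)^m$. Now apply (\ref{coinv}),
Lemma~\ref{conj} and Corollary~\ref{micro}. $\square$

{\bf 5.1.2} Map $\tC(N^m)$ to the total complexes through the flag
consisting of $W=0$. The poset of proper subspaces has this least element. So
Lemma~\ref{compress}, applied in each column, shows that
\[
\tC(N^m)\longrightarrow\Tot_\ph\,K(D,\cH_\ph)
\]
is a $p$-equivalence. Consider the commutative square
\[
\begin{array}{ccc}
\Tot_\ph\,K(D,P_{W_0})&\longrightarrow&\Tot_\ph\,K(D,\cH_\ph)\\
\downarrow&&\downarrow\\
K(D,P)&\longrightarrow&K(D,\cH).
\end{array}
\]
The left arrow is a $p$-equivalence by Proposition~\ref{waves}. For $p=1$ we
take $c=1$ and use $n\geq2$. For $p\geq2$ we take $c=2$, by
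Lemma~\ref{perfect}. Therefore, for every period $R$:
\begin{enumerate}
\item[(a)] the map $\tC(N^m)\to K(D,P)$ is injective on $H_p$;
\item[(b)] for $j\leq p$, the image of $H_jK(D,P)$ in $H_jK(D,\cH)$ comes
from $H_j\tC(N^m)$.
\end{enumerate}

{\bf 5.1.3} We return from periodic diffeomorphisms to compactly supported
ones.

\begin{lem}\label{compact}
The map $\tC(N^m)\to K(D,G)$ is a $p$-equivalence.
\end{lem}

{\it Proof:} For a ball $B'$ centred at $0$, let $G'\subset G$ and
$D'\subset D$ be the subgroups supported in $B'$. For a large period,
repeating $g$ periodically defines a homomorphism $\per:G'\to P$, and
$\per(g)$ acts on $D'$ as $g$ does. Every chain of $K(D,G)$ lies in some
$K(D',G')$. So injectivity on $H_p$ follows from 5.1.2(a).

We prove by induction on $j\leq p$ that $H_jK(D,G)$ comes from
$H_j\tC(N^m)$, which is zero for $j<p$. Thus we may assume that $K(D,G)$ is
acyclic below $j$. The group $G\rtimes\cH$ acts on $D$, and
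\[
K(D,G\rtimes\cH)\simeq\cC(\cH;K(D,G)).
\]
On any ball, an element of $\cH$ agrees with an element of $G$. So $\cH$ acts
trivially on the homology of $K(D,G)$. By (\ref{coinv}),
\begin{equation}\label{inj}
H_jK(D,G)\longrightarrow H_jK(D,G\rtimes\cH)\quad\mbox{is injective.}
\end{equation}

Let $y$ be a $j$-cycle of $K(D',G')$. The homomorphism
\[
D'\rtimes G'\longrightarrow(D\rtimes G)\times G',\qquad
(d,g)\mapsto((d,g),g),
\]
followed by the Alexander--Whitney map, sends $y$ to $y\otimes1+y'$. Here
$y'$ is a $j$-cycle of $K(D,G)\otimes\tC(G')$. This complex is acyclic below
$j+1$. So $y'$ bounds in $K(D'',G'')\otimes\tC(G')$, where the double primes
refer to some larger ball $B''$.

Now choose the period larger than the diameter of $B''$. Then
\[
\psi(g)=(g^{-1},\per(g))
\]
defines a homomorphism $G'\to G\rtimes\cH$. Its image commutes with
$D''\rtimes G''$, since $g^{-1}\per(g)$ is the identity on $B''$. So
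multiplication by $\psi$ defines a homomorphism
$(D''\rtimes G'')\times G'\to D\rtimes(G\rtimes\cH)$. It sends $((d,g),g)$ to
$(d,(1,\per(g)))$. As $y'$ bounds, it follows that $y$ is homologous in
$K(D,G\rtimes\cH)$ to the image of the cycle $\per(y)$ of $K(D,P)$. We
conclude by 5.1.2(b) and (\ref{inj}). $\square$

{\bf 5.1.4} We can now calculate the homology of the complex of errors.

\begin{prop}\label{errors}
The map $H_p(N)\to H_p(\cK)$ is an isomorphism.
\end{prop}

{\it Proof:} The $(m+1)$-tuples of elements of $G$ which are congruent modulo
$F$ form a group $G_m\cong F^m\rtimes G$. These groups form a simplicial
group. By 1.2.5(a), the complexes $\cC(G_m)$ resolve $\cC(G)/\cK$. Divide by
the constant simplicial complex $\cC(G)$. We find that $\cK$, shifted by one
degree, is quasi-isomorphic to the total complex of the $K(F^m,G)$,
$m\geq1$.

In the same way $\tC(N)$, shifted by one degree, is quasi-isomorphic to the
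total complex of the $K(N^m,N)$. The map $\tC(N^m)\to K(N^m,N)$ is a
$p$-equivalence by (\ref{coinv}), because $N$ acts by inner automorphisms. By
Lemma~\ref{compact}, each $K(N^m,N)\to K(F^m,G)$ is therefore a
$p$-equivalence between complexes which are acyclic below $p$. So the two
total complexes have the same homology in degree $p+1$. It remains to apply
Lemma~\ref{sums}. $\square$

\subsection{The infinite repetition}

{\bf 5.2.1} {\it Proof of Theorem~\ref{thin}:} We complete the induction on
$p$. By Corollary~\ref{micro}, it suffices to show that every
$z\in H_p(N(\La))$ vanishes.

Take the cycle $e$ of Proposition~\ref{newton}. By Proposition~\ref{errors}
for $\La'$, its class comes from a unique $z'\in H_p(N(\La'))$. Uniqueness
gives $z'=\rho Sz'$, so $z'=Sz'$ by Corollary~\ref{micro}. By
Proposition~\ref{errors} for $\La$, the restriction of $z'$ to $j=0$ is $z$.

Represent $z'$ by an ordinary cycle, and choose an ordinary chain bounding
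$z'-Sz'$. If $q_{\lambda,j}$ is flat on $\La'$, then
\[
q_{\lambda,j}\leq\big(\sup_iq_{\lambda,i}\big)^{1/2}\,q_{\lambda,j}^{1/2}.
\]
The first factor is flat on $\La$, and the second decreases faster than every
power of $2^{-j}$. So, for a slow flat scale $\tau$ on $\La$, both chains lie
in the group $N^\sharp$ defined like $N(\La')$, but for the scale
$\tau_\lambda2^{-j}$. This group is stable under $S$, and it is acyclic below
$p$ by the induction hypothesis.

Put $\kappa(x)=(1-\tau)x$, and let $T$ be a translation of length $\tau$. The
maps $\kappa^jT$ send the ball $\frac13\tau^2B$ to disjoint balls which
converge to $0$. For $g\in N^\sharp$ and small $\de_\lambda$ put
\[
\Psi(g)_\lambda=\prod_{j\geq0}(\kappa^jT)\,g_{\lambda,j}\,(\kappa^jT)^{-1}.
\]
The $j$-th factor is at $C^r$-distance at most
$2^{jr}\|g_{\lambda,j}-\id\|_r$ from the identity. For every $q$ this is
$O((\tau2^{-j})^q)$. Hence the product is smooth and flat, and it is
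supported in $2\tau B$. We obtain a homomorphism $\Psi:N^\sharp\to N(\La)$
with
\[
\Psi(g)=(Tg_0T^{-1})\cdot(\kappa\,\Psi(Sg)\,\kappa^{-1}),
\]
and the two factors have disjoint supports. On $2\tau B$, both $T$ and
$\kappa$ agree with elements of $N(\La)$; one cuts them off at a slow flat
scale. So (\ref{add}) gives
\[
\Psi_*z'=z+\Psi_*Sz'=z+\Psi_*z'.
\]
Hence $z=0$. $\square$

\subsection{The classifying space}

{\bf 5.3.1} Let $\Diff_c(\R^n)$ be the group of compactly supported
$C^\infty$ diffeomorphisms. Let $\BD_c(\R^n)$ be the homotopy fibre of the
map from the classifying space of the discrete group to that of the
topological group. A model for it is the smooth singular complex of
$\Diff_c(\R^n)$ modulo right translations.

\begin{theo}\label{group}
$H_p(\BD_c(\R^n);\Z)=0$ for $1\leq p\leq n$.
\end{theo}

{\it Proof:} Subdivide a given $p$-cycle until its simplices are $C^1$-close
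to constants. Convex interpolation deforms them into the affine simplices
with the same vertices, compatibly with faces and right translations.
Subdividing further, we get homologous cycles $z_m$, $m\in\N$, made of affine
simplices. Their edges have support in a fixed ball and tend to $\id$ in the
$C^\infty$ topology, uniformly as $m\to\infty$.

Conjugate $z_m$ by a dilation of ratio $\theta_m$. This does not change its
class, since on the support the dilation agrees with an element of the
identity component. If $\theta_m\to0$ slowly enough, the edges still tend to
$\id$, and their supports shrink to the origin. If now $\de_m\to0$ slowly
enough, the simplices of all the $z_m$ form a family in $N$ for the scale
$\de$.

Apply Theorem~\ref{thin} and Lemma~\ref{termwise}, which needs no bound on
the number of simplices. The $z_m$ bound chains whose edges form a flat
family. For large $m$ these chains consist of affine simplices of
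diffeomorphisms, so the given cycle bounds. $\square$

{\bf 5.3.2} {\it Proof of Theorem~\ref{main}:} The Mather--Thurston theorem
\cite{Thu1}, \cite{Mat3} (see also \cite{Mei}) gives a map
\[
\BD_c(\R^n)\longrightarrow\Omega^n\BG_n
\]
which is an isomorphism on integral homology. As $\BG_n$ is
$(n+1)$-connected \cite{Thu1}, the loop space is simply connected, and the
case $n=1$ is known. For $n\geq2$, Theorem~\ref{group} and the Hurewicz
theorem show that $\Omega^n\BG_n$ is $n$-connected. $\square$

\section{Applications in foliation theory}

{\bf 6.1.1} For a closed $n$-manifold $M$, the Mather--Thurston theorem says
that $\BD(M)$ has the homology of the space of sections of a bundle over $M$
with fibre $\BG_n$. By Theorem~\ref{main} this space is $n$-connected. The
Serre spectral sequence now gives the form of the conjecture stated in
\cite{Nar}.

\begin{cor}
For every closed $n$-manifold $M$, the map
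\[
B\Diff(M)^{\rm discrete}\longrightarrow B\Diff(M)
\]
is an isomorphism on integral homology in degrees $\leq n$, and it is
surjective in degree $n+1$.
\end{cor}

{\bf 6.1.2} Recall from \cite{Fuk}, or from section~6 of \cite{Wag}, that a
$g$-structure on a manifold $X$ is a $g$-valued $1$-form satisfying the
Maurer--Cartan equation. Let $g$ be the Lie algebra of $C^\infty$ vector
fields on a closed $n$-manifold $M$. Then a $g$-structure is a foliation of
$X\times M$ transverse to the fibres $M$, and such structures are classified
by $\BD(M)$. Gelfand--Fuks theory provides no characteristic classes for them
in degrees $1,\dots,n$. By 6.1.1 and the Atiyah--Hirzebruch spectral
sequence, they have no cobordism invariants of any kind in that range.

\begin{cor}
For this $g$, every $g$-structure on a closed oriented manifold $X$ of
dimension at most $n$ is cobordant to the zero structure on $X$.
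\end{cor}

{\bf 6.1.3} By Thurston's theorem \cite{Thu2}, a plane field of codimension
$n\geq2$ is homotopic to an integrable one if and only if the classifying map
of its normal bundle lifts to $B\Gamma_n$. By Theorem~\ref{main} the
obstructions to a lift lie in degrees at least $2n+2$.

\begin{cor}
On a manifold of dimension at most $2n+1$, every plane field of codimension
$n\geq2$ is homotopic to the tangent field of a $C^\infty$ foliation.
\end{cor}

{\bf 6.1.4} The proof uses cut-off functions and derivatives of all orders.
It says nothing about finite differentiability, or about real analytic and
holomorphic foliations. It also leaves open the calculation of the first
non-zero group $\pi_{2n+1}(\BG_n)$, since Lemma~\ref{capelli} and
Proposition~\ref{waves} both stop one degree too early for it.

\end{document}
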